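\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\bS}{\mathbf S}
\newcommand{\bN}{\mathbf N}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Large data and sharp decay for two dimensional wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the pointwise decay of wave maps from $\R^{1,2}$ into a closed Riemannian manifold, without smallness or symmetry. If the data approach a point $p$ like $|x|^{-\gamma}$, for any $\gamma>0$, then every scattering solution converges to $p$ at the rate of a free wave with such data, and this rate is optimal. For $\gamma>1$ there is no logarithmic loss, and the leading term is $A/\sqrt{t^2-|x|^2}$; on symmetric targets $A$ is a Noether charge of the data. The result covers every energy below that of the ground state, and every energy if the target is nonpositively curved. There are two main steps. First, on the hyperboloidal foliation the equation is a damped wave equation on $\Hy^2$, and the spectral gap turns qualitative convergence into a power rate for the energy. Second, this rate makes the solution almost linear in every boosted and rescaled unit cell, which allows us to control vector fields without a small initial norm.
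\end{abstract}

\section{Introduction}

Let $\M$ be a closed Riemannian manifold, isometrically embedded in $\R^m$. A wave map $\phi:\R^{1,2}\to\M$ is a solution of
\begin{equation}\label{eq:WM}
\Box\phi=\A_{ab}(\phi)\,Q(\phi^a,\phi^b),\qquad \Box=-\partial_t^2+\Delta,\qquad Q(f,g)=-\partial_tf\,\partial_tg+\nabla f\cdot\nabla g .
\end{equation}
Here $\A(q)$ is the second fundamental form at $q$, composed with the orthogonal projection onto $T_q\M$. Its values are normal to $\M$ at $q$. We ask how fast $\phi$ returns to a point $p\in\M$ when its data $(\phi_0,\phi_1)$ tend to $(p,0)$ at spatial infinity. Write
\[
r=|x|,\quad u=t-r,\quad v=t+r,\quad \jb a=1+|a|,\quad a_\pm=\max(\pm a,0).
\]

A free wave with compactly supported data is $O(\jb u^{-1/2}\jb v^{-1/2})$. Wong \cite{W} obtained this rate, up to a logarithm, for the cubic model of \eqref{eq:WM} with compactly supported data that are small in $H^5\times H^4$. He also proved global existence for small data with super-exponentially decaying tails. Dong \cite{D} allowed polynomial weights, again with a logarithmic loss. Hou, Tao and Yin \cite{HTY} obtained the rate $\jb v^{-1/2}\jb u^{-0.4}$ for a class of systems on $\R^2\times\mathbb T$ that includes the cubic model. All three works require a weighted norm of high order to be small.

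The large data theory is of a different kind. It builds on the small energy results of Tao \cite{Tao2} and Tataru \cite{Ta2}. Sterbenz and Tataru \cite{ST1,ST2} proved that solutions with energy below that of every nonconstant harmonic map are global and \emph{scatter}, meaning that a certain space-time norm $\bS$ is finite. For hyperbolic targets see also \cite{KS,Tao3}, and for large time behavior in the critical small data regime see \cite{KN}. The norm $\bS$ is invariant under scaling and translations, so it gives no rate. Rates for large data were obtained by Christodoulou and Tahvildar-Zadeh \cite{CT} in spherical symmetry, under geometric conditions on the target. We know of none without symmetry.

To see the difficulty, commute \eqref{eq:WM} with a vector field and apply the energy inequality. One is led to integrate $\|\phi-p\|_{L^\infty}\|\partial\phi\|_{L^\infty}$ in time, and this integral diverges even for free waves. The null form repairs the divergence, but only once vector field bounds are available. Smallness is what usually breaks this circle. For the quintic equation in three dimensions, where large data decay is known \cite{Lo}, a Strichartz norm can take its place. For \eqref{eq:WM} the Strichartz norms do not control the nonlinearity.

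The purpose of this paper is to show that no smallness is needed. We assume that for some $\gamma>0$
\begin{equation}\label{eq:data}
|\nabla^j(\phi_0-p)|+|x|\,|\nabla^j\phi_1|\le C_j|x|^{-\gamma-j}\qquad\text{for all $j\ge0$ and all large $|x|$}.
\end{equation}
The range $\gamma>0$ is exactly the one in which \eqref{eq:data} implies finite energy. Free waves with such data decay at the rate
\begin{equation}\label{eq:W}
W_\gamma=\begin{cases}
\jb v^{-\gamma}, & 0<\gamma<\frac12,\\
\jb v^{-1/2}\ln\big(2\jb v/\jb u\big), & \gamma=\frac12,\\
\jb v^{-1/2}\jb u^{1/2-\gamma}, & \frac12<\gamma<1,\\
\jb v^{-1/2}\jb u^{-1/2}\ln(2+u_+), & \gamma=1,\\
\jb v^{-1/2}\jb u^{-1/2}\jb{u_-}^{1-\gamma}, & \gamma>1.
\end{cases}
\end{equation}
We take $\gamma<3/2$ throughout. This loses nothing in the region $t\ge r$, where $W_\gamma$ is the same for all $\gamma>1$.

\begin{thm}\label{thm:intro}
Let $\phi:[0,\infty)\times\R^2\to\M$ be a smooth wave map whose data satisfy \eqref{eq:data}. The following are equivalent.
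\begin{enumerate}
\item[(a)] $\phi$ scatters: $\|\phi\|_{\bS[T,\infty)}<\infty$ for some $T$.
\item[(b)] $\sup_x|\phi(t,x)-p|\to0$ as $t\to\infty$.
\item[(c)] $|\phi-p|\lesssim W_\gamma$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:threshold}
Let smooth data satisfy \eqref{eq:data}. Suppose that their energy is less than that of every nonconstant harmonic map $\R^2\to\M$. Then the solution is global and $|\phi-p|\lesssim W_\gamma$. The same conclusion holds at every energy if $\M$ is nonpositively curved, or if the target is hyperbolic space $\Hy^d$.
\end{cor}

The precise version, Theorem \ref{thm:main}, includes derivatives and needs only $H^3\times H^2$ regularity on bounded sets. Section \ref{sec:tail} shows that $W_\gamma$ is optimal for every $\gamma$ and every target, and computes the leading term when $\gamma>1$. It also recovers all the estimates of Wong's main theorem, without the smallness and without the logarithm.

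Hypothesis (a) cannot be dropped, since harmonic maps do not decay. By \cite[Theorem 1.5]{ST2}, a smooth global solution that does not scatter bubbles off a harmonic map. So there is no intermediate behavior: a global solution either bubbles or decays at the linear rate. Our constants depend on the solution, and we do not bound them in terms of the data.

The proof begins by subtracting a small solution that carries the tail of the data (Section \ref{sec:small}). The difference is supported in a forward cone. On the hyperboloids of that cone it solves a damped wave equation on $\Hy^2$, and (b) alone forces its energy to decay like a power (Section \ref{sec:damp} and Lemma \ref{lem:energy}). The solution is then small in a subcritical norm in every boosted and rescaled unit cell, so it is almost linear there (Section \ref{sec:local}). Gluing the cells gives $C^1$ decay on the hyperboloids. After that, vector fields can be commuted, and the fundamental solution (Section \ref{sec:fund}) gives the sharp rate.

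Several of the tools are borrowed. The hyperboloidal setting and the idea of perturbing around a dispersive background come from \cite{W}. The monotonicity of the hyperboloidal energy is that of the scaling multiplier, as used in \cite{ST2,Tao3}. We compare two wave maps in the manner of Struwe \cite{St}. The ghost weight is Alinhac's \cite{Al}, and the iteration in Section \ref{sec:local} is Tataru's \cite{Ta1}. The new part is the passage from qualitative convergence to vector field bounds in Section \ref{sec:main}.

\section{Vector fields and hyperboloids}\label{sec:prelim}

Translate $\R^m$ so that $p=0$. Let $\Pi$ be the orthogonal projection onto $T_p\M$, and let $\iota$ be the inverse of $\Pi|_\M$ near $p$. Where $\phi$ is near $p$, equation \eqref{eq:WM} is equivalent to the following equation for $\varphi=\Pi\phi$:
\begin{equation}\label{eq:chart}
\Box\varphi=G_{ab}(\varphi)\,Q(\varphi^a,\varphi^b),\qquad G(0)=0 .
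\end{equation}
Here $G(0)=0$ because $\Pi\A(p)=0$. We extend $G$ to a smooth compactly supported function and suppress the indices. If $\Phi$ and $\varphi=\Phi+w$ both solve \eqref{eq:chart}, then
\begin{equation}\label{eq:diff}
\Box w=G(\varphi)Q(w,w)+2G(\varphi)Q(\Phi,w)+\big(G(\varphi)-G(\Phi)\big)Q(\Phi,\Phi).
\end{equation}

Let $Y$ denote any of the vector fields
\[
L^i=t\partial_i+x^i\partial_t,\qquad \Omega=x^1\partial_2-x^2\partial_1,\qquad S=t\partial_t+x^i\partial_i .
\]
Let $Z$ denote any of these or a coordinate derivative. We write $Y^\alpha$, $Z^\alpha$ for strings of length $|\alpha|$. We set $|f|_n=\sum_{|\alpha|\le n}|Z^\alpha f|$ and $|Zf|=\sum_Z|Zf|$. With $\partial=(\partial_t,\nabla)$ and $\bar\partial_i=\partial_i+\frac{x^i}r\partial_t$, one has the standard estimates
\begin{equation}\label{eq:vf}
|Zf|\approx\jb u|\partial f|+\jb v|\bar\partial f|,\qquad
|Q(f,g)|\lesssim|\bar\partial f||\partial g|+|\partial f||\bar\partial g|\lesssim\frac{|Zf||Zg|}{\jb u\jb v}.
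\end{equation}
Moreover, $\Box\psi=fQ(g,h)$ implies
\begin{equation}\label{eq:leibniz}
\Box Z^\alpha\psi=\sum Z^{\alpha_1}f\;Q(Z^{\alpha_2}g,Z^{\alpha_3}h),
\end{equation}
where the sum runs over the splittings of $\alpha$ into three substrings. We shall also use the Klainerman--Sobolev inequality \cite{K}
\begin{equation}\label{eq:KS}
\jb u^{1/2}\jb v^{1/2}|f(t,x)|\lesssim\big\||f|_2(t)\big\|_{L^2(\R^2)} .
\end{equation}

In the cone $\{t>r\}$ put
\[
\tau=\sqrt{t^2-r^2}=e^\sigma,\qquad t=\tau\cosh\rho,\qquad x=\tau\sinh\rho\,(\cos\theta,\sin\theta).
\]
This identifies the cone with the cylinder $\R_\sigma\times\Hy^2$, and
\[
\LL:=-\tau^2\Box=\partial_\sigma^2+\partial_\sigma-\Delta_H,\qquad
\tau^2Q(f,g)=-\partial_\sigma f\,\partial_\sigma g+\nabla_Hf\cdot\nabla_Hg .
\]
The fields $Y$ commute with $\LL$ and act as derivations on $\tau^2Q$. Give the cylinder its Riemannian product metric, with connection $D$, and set
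\[
\|f\|_j^2=\sum_{i\le j}\int_{\Hy^2}|D^if(\sigma,\cdot)|^2 .
\]
This is a function of $\sigma$. Sobolev norms on subsets of the cylinder refer to the same metric.

\begin{lem}\label{lem:sob}
We have $|D^jf|\lesssim\sum_{|\alpha|\le j}|Y^\alpha f|$ and $|D^2f|\lesssim\sum_{|\alpha|\le1}|DY^\alpha f|$. Furthermore,
\begin{equation}\label{eq:GS}
\cosh\rho\;|f|^2\lesssim\sum_{|\alpha|\le1}\|Y^\alpha f\|_1^2 .
\end{equation}
In the region $u\ge1$ we have $|f|_j\lesssim\sum_{|\alpha|\le j}|Y^\alpha f|$.
\end{lem}

Inequality \eqref{eq:GS} is a variant of the global Sobolev inequality of \cite{W}.

\begin{proof}
For $\rho\le1$ the fields $S,L^1,L^2$ form a frame. There the first two claims follow by compactness, and \eqref{eq:GS} follows from $H^2\subset L^\infty$.

For $\rho\ge1$ use the orthonormal frame $S$, $\partial_\rho=\cos\theta\,L^1+\sin\theta\,L^2$, $\Omega/\sinh\rho$. This frame and the coefficients $\cos\theta$, $\sin\theta$, $1/\sinh\rho$ have bounded $D$-derivatives, which gives the first two claims. On $[\rho_0,\rho_0+1]\times\mathbb S^1$ the supremum of $|f|^2$ is bounded by a constant times
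\[
\iint|f|^2+|\partial_\rho f|^2+|\Omega f|^2+|\partial_\rho\Omega f|^2\,d\rho\,d\theta .
\]
The area element is $\sinh\rho\,d\rho\,d\theta$, so \eqref{eq:GS} follows.

For the last claim, note that
\[
\tau^2\partial_t=tS-x^iL^i,\qquad \tau^2\partial_1=tL^1-x^1S+x^2\Omega,\qquad \tau^2\partial_2=tL^2-x^2S-x^1\Omega .
\]
On $u\ge1$ the functions $t/\tau^2$ and $x^i/\tau^2$ are bounded, together with all their $Z$-derivatives.
\end{proof}

\section{Decay of linear waves: the fundamental solution}\label{sec:fund}

Estimates of the following type are classical; see \cite{Ku,Ts}. We prove the form we need.

\begin{lem}\label{lem:fund}
Let $\kappa>0$. Suppose that $f$ is $C^1$, that $\Box f=F$ on $[0,T_*)\times\R^2$, and that
\[
|f(0,x)|+\jb x|\partial f(0,x)|\le\jb x^{-\gamma},\qquad |F|\le\jb v^{-1-\gamma-\kappa}\jb u^{\kappa-1}.
\]
Then $|f|\lesssim W_\gamma$. If $\gamma>1$ and $T_*=\infty$, then for $u\ge1$
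\begin{equation}\label{eq:lintail}
f=\frac A\tau+O\Big(\frac{u^{1-\gamma}}\tau\Big),\qquad 2\pi A=\int\partial_tf(0,x)\,dx-\iint F\,dx\,dt .
\end{equation}
\end{lem}

\begin{proof}
Write $f_0=f(0,\cdot)$ and $f_1=\partial_tf(0,\cdot)$. Suppose first that the data and $F$ are supported in $\{v\le1\}$, and that $|F|\le b(u)$ with $b$ supported in $[-1,1]$. We claim that
\begin{equation}\label{eq:unit}
|f|\lesssim\big(\|f_0\|_{C^1}+\|f_1\|_{L^\infty}+\|b\|_{L^1}\big)\jb u^{-1/2}\jb v^{-1/2}.
\end{equation}

By Poisson's formula the data contribute at most $(1+t^{-1})J$ times their norm, where
\[
J=\int_{|y|\le1}(t^2-|x-y|^2)_+^{-1/2}\,dy .
\]
We have $J\le2\pi t$, and $J=0$ for $r>t+1$. Polar coordinates about $x$ give $J\lesssim t^{-1/2}\int_{r-1}^{r+1}(t-\ell)_+^{-1/2}d\ell\lesssim t^{-1/2}\jb u^{-1/2}$. So the data obey \eqref{eq:unit}.

Foliate the source by the cones $s=|y|+c$. It contributes at most $\int b(c)I(t-c,x)\,dc$, where
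\[
I(t,x)=\int_{|y|\le1,\ |y|+|x-y|<t}\frac{dy}{\sqrt{(t-|y|)^2-|x-y|^2}} .
\]
This vanishes unless $t>r$. Let $\ell=|y|$, let $\theta\in[-\pi,\pi]$ be the angle between $x$ and $y$, and put $q=t-r\cos\theta$. The radicand equals $\tau^2-2\ell q$. Integrating in $\ell$ gives
\[
I\lesssim\tau^{-1}\int_{-\pi}^\pi\min(1,\tau^2/q)\,d\theta .
\]
Since $\int d\theta/q=2\pi/\tau$, we get $I\lesssim1$. Since $q\gtrsim t\theta^2$, we also get $I\lesssim\tau^{-1}\min(1,\sqrt u)$. Together these give $I\lesssim\jb u^{-1/2}\jb v^{-1/2}$, and \eqref{eq:unit} follows.

In general write $f=\sum f_T$ over dyadic $T\ge1$. Here $f_T$ has data and source supported in $\{T/4\le v\le T\}$, or in $\{v\le1\}$ when $T=1$. Rescale by $T$ and apply \eqref{eq:unit}. The three norms are $O(T^{-\gamma})$, so
\begin{equation}\label{eq:piece}
|f_T|\lesssim\frac{T^{1-\gamma}}{\sqrt{(T+v)(T+|u|)}} .
\end{equation}
Both $u$ and $v$ are nondecreasing along future directed causal curves. Hence $f_T(t,x)=0$ unless $u_-\le T\le4\jb v$. Summing separately over $T\le\jb u$ and $T>\jb u$, we find
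\begin{equation}\label{eq:sum}
|f|\lesssim\sum_{u_-\le T\le4\jb v}\frac{T^{1-\gamma}}{\sqrt{\jb v(T+|u|)}}\approx W_\gamma .
\end{equation}

Now let $\gamma>1$ and $u\ge1$. Let $A_T$ be the constant of \eqref{eq:lintail} formed from $f_T$. The velocity and the source of $f_T$ have $L^1$ norm $O(T^{1-\gamma})$, and its initial value has $L^1$ norm $O(T^{2-\gamma})$.

Suppose $T\le u/6$ and $s+|y|\le T$. Then $(t-s)^2-|x-y|^2$ differs from $\tau^2$ by at most $3Tv\le\tau^2/2$. So the fundamental solution equals $(2\pi\tau)^{-1}(1+O(T/u))$ there, and its time derivative is $O(1/(\tau u))$. Thus
\[
f_T=A_T/\tau+O\big(T^{2-\gamma}/(\tau u)\big).
\]
For $T>u/6$, both $f_T$ and $A_T/\tau$ are $O(T^{1-\gamma}/\tau)$, by \eqref{eq:piece}. Summing in $T$ gives \eqref{eq:lintail}.
\end{proof}

\section{Decay of linear waves: damping on hyperboloids}\label{sec:damp}

The spectral gap of $\Hy^2$ \cite{McK} is the inequality $\int|\nabla_Hf|^2\ge\frac14\int|f|^2$. Together with the term $\partial_\sigma$ in $\LL$, it makes the energy decay. Fix $0<\delta<\lambda<1/2$.

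\begin{lem}\label{lem:damp}
Let $\psi$ be a vector valued function for $\sigma\ge\sigma_0$, with compact support in each slab $\sigma_0\le\sigma\le\sigma_1$.
\begin{enumerate}
\item[(i)] If $\int_{\Hy^2}\LL\psi\cdot(\partial_\sigma\psi+\lambda\psi)\le o(1)\|\psi\|_1^2$ as $\sigma\to\infty$, then $\|\psi\|_1\lesssim e^{-\delta\sigma}$.
\item[(ii)] There is a constant $C$, depending only on $\delta$, such that for all $\sigma_1>\sigma_0$
\[
\int_{\sigma_0}^{\sigma_1}e^{2\delta\sigma}\|\psi\|_3^2\,d\sigma\le C(\psi,\sigma_0)+C\int_{\sigma_0}^{\sigma_1}e^{2\delta\sigma}\|\LL\psi\|_2^2\,d\sigma .
\]
\end{enumerate}
\end{lem}

By mollification, it is enough in (i) that $\psi\in H^1_{loc}$ and $\LL\psi\in L^2_{loc}$. In (ii) it is enough that $\psi\in H^3_{loc}$ and $\LL\psi\in H^2_{loc}$.

\begin{proof}
Set
\[
E=\int_{\Hy^2}|\partial_\sigma\psi+\lambda\psi|^2+|\nabla_H\psi|^2-\lambda(1-\lambda)|\psi|^2 .
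\]
Since $\lambda(1-\lambda)<1/4$, the spectral gap gives $E\approx\|\psi\|_1^2$. The function $\tilde\psi=e^{\lambda\sigma}\psi$ solves
\[
\partial_\sigma^2\tilde\psi+(1-2\lambda)\partial_\sigma\tilde\psi-\Delta_H\tilde\psi-\lambda(1-\lambda)\tilde\psi=e^{\lambda\sigma}\LL\psi .
\]
Multiplying by $\partial_\sigma\tilde\psi$ and integrating gives
\[
E'+2\lambda E\le2\int_{\Hy^2}\LL\psi\cdot(\partial_\sigma\psi+\lambda\psi).
\]
This proves (i). By Cauchy--Schwarz it also gives
\[
(e^{2\delta\sigma}E)'+(\lambda-\delta)e^{2\delta\sigma}E\lesssim e^{2\delta\sigma}\|\LL\psi\|_0^2 .
\]
Integrate this for each of $\psi$, $\partial_\sigma\psi$, $\partial_\sigma^2\psi$ and $\Delta_H\psi$. Elliptic regularity on $\Hy^2$ then gives (ii).
\end{proof}

\section{Small data with slow decay}\label{sec:small}

This section constructs the solution that will carry the tail of the data. For smooth data for \eqref{eq:chart} and $0<\delta<1/2$, put
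\[
M_n=\sup_x\Big(\jb x^\delta|\Phi(0,x)|+\sum_{j\le n}\jb x^{1+\delta+j}|\nabla^j\partial\Phi(0,x)|\Big).
\]

\begin{prop}\label{prop:small}
Suppose that $M_n<\infty$ for all $n$ and that $M_8$ is sufficiently small. Then \eqref{eq:chart} has a smooth solution $\Phi$ for all $t\ge0$. It satisfies $|\Phi|\lesssim M_8$, and $|\Phi|_n\lesssim_n\jb v^{-\delta}$ for every $n$.
\end{prop}

\begin{proof}
Cutting off the data at a large radius increases each $M_n$ by at most a constant factor, and does not change the solution in a large backward cone. So we may assume compact support, provided that our bounds depend only on the $M_n$.

Let $n\ge8$ and $j=\lfloor n/2\rfloor$. Suppose that on some time interval $[0,T]$
\begin{equation}\label{eq:BA}
\jb v^\delta|\Phi|_{j+1}+\jb u^{1/2}\jb v^{1/2}|\partial\Phi|_j\le K .
\end{equation}
We show that on the same interval
\begin{equation}\label{eq:BC}
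\jb v^\delta|\Phi|_{n-3}+\jb u^{1/2}\jb v^{1/2}|\partial\Phi|_{n-2}\lesssim M_n .
\end{equation}
The implicit constants in this proof depend only on $n$, $\delta$, $G$ and upper bounds for $K$ and $M_n$. With $n=8$ and $K=1$, this implication closes a continuity argument when $M_8$ is small. For $n\ge8$, estimate \eqref{eq:BC} implies \eqref{eq:BA} with $n+1$ in place of $n$. The proposition then follows by induction.

The main point is that, for $|\alpha|\le n$,
\begin{equation}\label{eq:source}
|\Box Z^\alpha\Phi|\lesssim\sum_{|\beta|\le|\alpha|}\jb v^{-1-\delta}|\partial Z^\beta\Phi|+\jb v^{-1/2-\delta}\jb u^{-1/2}|\bar\partial Z^\beta\Phi| .
\end{equation}
Consider a term $Z^{\alpha_1}(G(\Phi))\,Q(Z^{\alpha_2}\Phi,Z^{\alpha_3}\Phi)$ of \eqref{eq:leibniz}, with $|\alpha_2|\le|\alpha_3|$. Since $G(0)=0$, its first factor is $O(|\Phi|_{|\alpha_1|})$. Since $|\alpha_2|\le j$, estimates \eqref{eq:vf} and \eqref{eq:BA} give
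\[
|Q(Z^{\alpha_2}\Phi,Z^{\alpha_3}\Phi)|\lesssim\jb v^{-1-\delta}|\partial Z^{\alpha_3}\Phi|+\jb u^{-1/2}\jb v^{-1/2}|\bar\partial Z^{\alpha_3}\Phi| .
\]
If $|\alpha_1|\le j$, the first factor is $O(\jb v^{-\delta})$ and we are done. Otherwise $|\alpha_3|\le j$, so the null form is $O(\jb v^{-3/2-\delta}\jb u^{-1/2})$. We then use
\[
|\Phi|_{|\alpha_1|}\lesssim|\Phi|+\sum_{|\beta|<|\alpha_1|}\jb u|\partial Z^\beta\Phi|+\jb v|\bar\partial Z^\beta\Phi|
\]
and treat the term $|\Phi|$ as in the first case. This proves \eqref{eq:source}.

The ghost weight inequality \cite{Al} states that
\[
\|\partial\psi(t)\|_{L^2}^2+\int_0^t\!\!\int\jb u^{-1-\delta}|\bar\partial\psi|^2\lesssim\|\partial\psi(0)\|_{L^2}^2+\int_0^t\!\!\int|\Box\psi||\partial\psi| .
\]
Apply it to all $Z^\alpha\Phi$ with $|\alpha|\le n$. For any $\epsilon>0$,
\[
\jb v^{-1/2-\delta}\jb u^{-1/2}ab\le\epsilon\jb u^{-1-\delta}a^2+\epsilon^{-1}\jb v^{-1-\delta}b^2 .
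\]
So the terms of \eqref{eq:source} containing $\bar\partial$ can be absorbed, and Gronwall's inequality gives $\||\partial\Phi|_n(t)\|_{L^2}\lesssim M_n$. By \eqref{eq:KS} we obtain the bound on $|\partial\Phi|_{n-2}$ in \eqref{eq:BC}.

Integrate that bound from $t=0$ along the incoming rays $v=\text{const}$. This gives $|\Phi|_{n-2}\lesssim M_n$, and hence $|\bar\partial Z^\beta\Phi|\lesssim M_n\jb v^{-1}$ for $|\beta|\le n-3$. Now \eqref{eq:source} yields
\[
|\Box Z^\alpha\Phi|\lesssim M_n\jb v^{-3/2-\delta}\jb u^{-1/2}\qquad(|\alpha|\le n-3).
\]
Lemma \ref{lem:fund}, with $\gamma=\delta$ and $\kappa=1/2$, completes the proof of \eqref{eq:BC}.
\end{proof}

\section{A local perturbation result}\label{sec:local}

We first record what we use from the critical theory. Let $P_j$ be the spatial Littlewood--Paley projections, and write $f_j=P_jf$. For each time interval $I$, Sterbenz and Tataru \cite{ST1} define norms $\bS=\bS[I]$ and $\bN=\bN[I]$, following \cite{Ta1,Tao2,Ta2}. We need only the properties below, in which $\vartheta>0$ is an absolute constant and $t_0\in I$. Properties (S1)--(S3) are contained in \cite[Proposition 2.3]{ST1}, together with the fact that $\bS$ includes the energy and Strichartz norms.

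\begin{enumerate}
\item[(S1)] $\|f\|_\bS^2=\|f\|_{L^\infty}^2+\sum_j\|f_j\|_\bS^2$, and
\[
\|\partial f_j\|_{L^\infty_tL^2_x}+2^{j/6}\|f_j\|_{L^6_tL^\infty_x}\lesssim\|f_j\|_\bS\lesssim\|\partial f_j(t_0)\|_{L^2}+\|\Box f_j\|_\bN .
\]
\item[(S2)] If $j^*$ is the largest of the $j_i$, then
\begin{align*}
\|P_j(f_{j_1}g_{j_2})\|_\bS&\lesssim2^{-\vartheta(j^*-j)}\|f_{j_1}\|_\bS\|g_{j_2}\|_\bS,\\
\|P_j\big(f_{j_1}Q(g_{j_2},h_{j_3})\big)\|_\bN&\lesssim2^{-\vartheta(j^*-j)}\|f_{j_1}\|_\bS\|g_{j_2}\|_\bS\|h_{j_3}\|_\bS .
\end{align*}
\item[(S3)] Let $H$ be smooth and bounded with bounded derivatives, with $H(0)=0$. Let $c_j>0$ satisfy $2^{-3}\le c_{j+1}/c_j\le2^\vartheta$. If $\|f\|_\bS\le1$ and $\|f_j\|_\bS\le c_j$ for all $j$, then $\|P_jH(f)\|_\bS\lesssim c_j$.
\item[(S4)] \cite[Theorems 1.3 and 4.1]{ST1} There are $\vartheta_0>0$ and a function $\epsilon(E)>0$ with the following property. Let $\phi$ be a wave map on $I$ with energy $E$ and $\sup_j\|P_j\phi\|_{L^\infty(I\times\R^2)}\le\epsilon(E)$. Then $\|\phi\|_{\bS[I]}<\infty$. If also $\|\partial P_j\phi(t_0)\|_{L^2}\lesssim2^{-\vartheta_1|j|}$ for some $0<\vartheta_1\le\vartheta_0$, then $\|P_j\phi\|_{\bS[I]}\lesssim2^{-\vartheta_1|j|}$.
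\end{enumerate}

Write $f[t]=(f(t),\partial_tf(t))$ and $\mathcal H^s=H^s(\R^2)\times H^{s-1}(\R^2)$. The next lemma says that smallness just above the energy norm makes the evolution almost linear in $\mathcal H^3$, even if the $\mathcal H^3$ norm is large.

\begin{lem}\label{lem:local}
Let $1<s<2$. Let $\Phi[0],w[0]\in\mathcal H^3$ be supported in the unit disc, and suppose that
\[
\|\Phi[0]\|_{\mathcal H^3}+\|w[0]\|_{\mathcal H^s}\le\mu ,
\]
with $\mu$ sufficiently small depending on $s$. Then \eqref{eq:chart} has solutions $\Phi$ and $\Phi+w$ on $[0,1]$ with these data. If $w^{lin}$ is the free wave with data $w[0]$, then
\[
\|w-w^{lin}\|_{H^3([0,1]\times\R^2)}\lesssim\mu\,\|w[0]\|_{\mathcal H^3}.
\]
\end{lem}

\begin{proof}
By approximation we may assume that the data are smooth. Take $I=[0,1]$. For functions supported in $|x|\le2$ put
\[
[f]_0=\sum_j\|f_j\|_\bS,\qquad [f]_2=[f]_0+\Big(\sum_j2^{4j}\|f_j\|_\bS^2\Big)^{1/2}.
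\]
Let $\Box^{-1}$ denote the solution operator with zero data. The terms in (S2) vanish unless $j\le j^*+O(1)$. We sum the lower frequency factors in $\ell^1$ and apply Schur's test to the remaining one. For $i\in\{0,2\}$ this gives
\begin{equation}\label{eq:tame}
\begin{aligned}
[fg]_i&\lesssim[f]_i[g]_0+[f]_0[g]_i,\\
[\Box^{-1}(fQ(g,h))]_i&\lesssim[f]_i[g]_0[h]_0+[f]_0[g]_i[h]_0+[f]_0[g]_0[h]_i .
\end{aligned}
\end{equation}
Next apply (S3) with $c_j=\sum_l\min(2^{-3(j-l)},2^{\vartheta(j-l)})\|f_l\|_\bS$. It gives
\begin{equation}\label{eq:moser}
[H(f)]_i\lesssim[f]_i\qquad\text{if $[f]_0$ is small}.
\end{equation}
Finally, a free wave with data supported in the unit disc satisfies $[f]_0\lesssim\|f[0]\|_{\mathcal H^s}$ and $[f]_2\lesssim\|f[0]\|_{\mathcal H^3}$. The support condition controls the low frequencies here.

Let $\varphi[0]=\Phi[0]+w[0]$. We estimate differences of values of $G$ by writing
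\[
G(f)-G(g)=(f-g)\cdot\int_0^1G'(g+a(f-g))\,da .
\]
By \eqref{eq:tame} and \eqref{eq:moser}, the Picard iterates for \eqref{eq:chart} with data $\varphi[0]$ are $O(\mu)$ in $[\cdot]_0$, contract in that norm, and are $O(\|\varphi[0]\|_{\mathcal H^3})$ in $[\cdot]_2$. Their limit $\varphi$ is an $\mathcal H^3$ solution, and hence smooth. The same applies to $\Phi$. Thus
\[
[\Phi]_2+[w]_0\lesssim\mu,\qquad [w]_2<\infty,\qquad [G(\varphi)-G(\Phi)]_2\lesssim[w]_2 .
\]

Let $\zeta=w-w^{lin}$ and $M=\|w[0]\|_{\mathcal H^3}$. By \eqref{eq:diff} and \eqref{eq:tame} we have $[\zeta]_2\lesssim\mu^2[w]_2$. Therefore $[w]_2\lesssim M$ and
\begin{equation}\label{eq:zeta}
\sup_t\|\zeta[t]\|_{\mathcal H^3}\lesssim\mu^2M .
\end{equation}

It remains to treat the higher time derivatives. We have $\partial_t^2\zeta=\Delta\zeta-F$, where $F=\Box w$. Use the equations to eliminate $\partial_t^2w$ and $\partial_t^2\Phi$, and recall that $w$ and $\partial\Phi$ are bounded. Then \eqref{eq:diff} gives
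\[
|F|+|\partial F|\lesssim|\partial w|^2+|\partial w|^3+\big(|\partial w|+|\partial\Phi|\big)|\nabla\partial w|+\big(|\partial\Phi|+|\nabla\partial\Phi|\big)\big(|w|+|\partial w|\big).
\]
At each time $\|\partial\Phi\|_{H^2}+\|\partial w\|_{L^2}\lesssim\mu$ and $\|w[t]\|_{\mathcal H^3}\lesssim M$. By interpolation,
\[
\|\partial w\|_{L^\infty}+\|\nabla\partial w\|_{L^2}\lesssim\min\big(M,\sqrt{\mu M}\big).
\]
Hence $\|F\|_{L^2}+\|\partial F\|_{L^2}\lesssim\mu M$. Together with \eqref{eq:zeta}, this proves the lemma.
\end{proof}

\section{Two-dimensional wave maps with large data}\label{sec:main}

We now state the precise form of Theorem \ref{thm:intro}.

\begin{thm}\label{thm:main}
Let $k\ge2$ be an integer and let $0<\gamma<3/2$. Let
\[
\phi\in C([0,\infty);H^{k+1}_{loc})\cap C^1([0,\infty);H^k_{loc})
\]
be a wave map into $\M$ whose data are smooth outside a compact set and satisfy \eqref{eq:data}. Then each of the conditions (a) and (b) of Theorem \ref{thm:intro} is equivalent to
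\begin{equation}\label{eq:main}
|Z^\alpha(\phi-p)|\lesssim W_\gamma\qquad\text{for all }|\alpha|\le k-2 .
\end{equation}
\end{thm}

It is clear that \eqref{eq:main} implies (b). For the rest of the proof fix
\[
\gamma/3<\delta<\min(\gamma,1/2),\qquad \delta<\lambda<1/2 ,
\]
and recall that $p=0$.

We start by removing the tail of the data. Let $\chi$ be a smooth cutoff equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. The data $(1-\chi(x/R))\,\Pi\phi[0]$ have $M_8=O(R^{\delta-\gamma})$. For large $R$, Proposition \ref{prop:small} gives a global solution $\Phi$ of \eqref{eq:chart} with these data. Then $\Psi=\iota(\Phi)$ is a wave map, and by finite speed of propagation
\begin{equation}\label{eq:background}
|\Phi|_n+|\Psi|_n\lesssim_n\jb v^{-\delta}\quad\text{for all }n,\qquad \phi=\Psi\quad\text{for }r\ge t+2R .
\end{equation}

\begin{lem}\label{lem:qual}
Conditions (a) and (b) are equivalent. When they hold, there are $T$ and $\vartheta_2>0$ such that
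\begin{equation}\label{eq:holder}
\|\partial\phi(t',\cdot+y)-\partial\phi(t,\cdot)\|_{L^2(\R^2)}\lesssim\big(|t-t'|+|y|\big)^{\vartheta_2}\qquad\text{for }t,t'\ge T,\ y\in\R^2 .
\end{equation}
\end{lem}

\begin{proof}
We first show that either condition implies
\begin{equation}\label{eq:ED}
\sup_j\|P_j\phi(t)\|_{L^\infty}\to0\qquad(t\to\infty).
\end{equation}
For (b) this is immediate. Assume (a). By (S1), $\|P_j\phi\|_{L^\infty([T,\infty)\times\R^2)}\to0$ as $|j|\to\infty$. For fixed $j$, the function $t\mapsto\|P_j\phi(t)\|_{L^\infty}$ lies in $L^6$ by (S1). It is Lipschitz by Bernstein's inequality and conservation of energy, so it tends to zero. This gives \eqref{eq:ED}.

Now assume \eqref{eq:ED}. For large $T$, (S4) applies on $[T,\infty)$ and gives (a). By \eqref{eq:background} we have $|\partial^i\phi(T,x)|\lesssim|x|^{-i-\delta}$ for large $|x|$. Hence $\partial\phi(T)\in H^1\cap L^q$ for some $q<2$. So the second part of (S4) applies with some $\vartheta_1>0$, and
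\[
\|P_j\phi(t)\|_{L^\infty}+\|\partial P_j\phi(t)\|_{L^2}\lesssim2^{-\vartheta_1|j|}\qquad(t\ge T).
\]
Since $\phi=\sum_jP_j\phi$, this bound and \eqref{eq:ED} give (b) by dominated convergence.

Finally, $\|\Box\phi(t)\|_{L^1}$ is bounded by the energy, so $\|\partial^2P_j\phi(t)\|_{L^2}\lesssim2^j$ by Bernstein's inequality. With $h=|t-t'|+|y|$, the left side of \eqref{eq:holder} is therefore at most a constant times
\[
\sum_j\min(2^jh,2^{-\vartheta_1|j|})\lesssim h^{\vartheta_1/(1+\vartheta_1)}.\qedhere
\]
\end{proof}

From now on assume (b). Until the last step of the proof, we translate time so that the data are given at $t=2R+1$. This changes $|\cdot|_n$, $\jb u$ and $\jb v$ only by bounded factors. Put
\[
\varphi=\Pi\phi,\qquad w=\varphi-\Phi=\Pi(\phi-\Psi).
\]
The difference $\phi-\Psi$ is supported in $\{u\ge1\}$. In that region
\begin{equation}\label{eq:ttau}
\tau\le t\le\tau^2 .
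\end{equation}
In particular, its support meets each set $\{\sigma\le\sigma_1\}$ in a compact set. For large $\sigma$, condition (b) shows that $\varphi$ solves \eqref{eq:chart}. By Lemma \ref{lem:sob} and \eqref{eq:background}, all $D$- and $Y$-derivatives of $\Phi$ and $\Psi$ are $O(e^{-\delta\sigma})$.

The next lemma turns qualitative convergence into a rate. No pointwise bound on $D\phi$ is available at this stage, so the proof must use the geometry of the equation.

\begin{lem}\label{lem:energy}
$\|w\|_1\lesssim e^{-\delta\sigma}$.
\end{lem}

\begin{proof}
Let $\psi=\phi-\Psi$. Subtracting the equations \eqref{eq:WM} for $\phi$ and $\Psi$ gives
\[
\LL\psi=-\A(\phi)\,\tau^2Q(\psi,\psi)+O\big(|D\Psi||D\psi|+|D\Psi|^2|\psi|\big).
\]
The first term is $O(|D\psi|^2)$ and is normal to $\M$ at $\phi$. The vector $\partial_\sigma\phi$ is tangent at $\phi$, and $\partial_\sigma\Psi$ is tangent at $\Psi$. So the component of $\partial_\sigma\psi$ normal at $\phi$ is $O(|\psi||D\Psi|)$. Consequently
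\[
|\LL\psi\cdot(\partial_\sigma\psi+\lambda\psi)|\lesssim\big(|\psi|+|D\Psi|\big)\big(|D\psi|^2+|\psi|^2\big).
\]
The first factor on the right tends to zero uniformly as $\sigma\to\infty$, by (b) and \eqref{eq:background}. Lemma \ref{lem:damp}(i) now gives the claim.
\end{proof}

\begin{lem}\label{lem:C1}
$|w|+|Dw|\lesssim e^{-\delta\sigma}$.
\end{lem}

\begin{proof}
Let $B\subset\R^{1+2}$ be the Euclidean ball of radius $0.01$ about $(1,0,0)$, and let
\[
B^-=\{0.89\le t\le0.9,\ |x|\le0.2\}.
\]
We use two facts about these sets. First, $\sup_{B^-}\tau<\inf_B\tau$. Second, for each $t_1\in[0.89,0.9]$, the ball $B$ lies in the domain of dependence of $\{t_1\}\times\{|x|\le0.15\}$.

For $z$ in the cone, let $g_z$ be the composition of a pure boost and a dilation that sends $(1,0,0)$ to $z$. It preserves \eqref{eq:chart}, commutes with $\LL$, and is an isometry of the cylinder. Write $f_z=f\circ g_z$. The Sobolev norms of $f$ on $g_zB$ and $g_zB^-$ are comparable, uniformly in $z$, to the Euclidean norms of $f_z$ on $B$ and $B^-$.

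\emph{Step 1: one cell.} We claim that there is a nonincreasing function $\mu(\sigma)\to0$ with the following property. For every $z$ with $\sigma(z)$ large, there is a function $\zeta^z$ on $g_zB$ such that
\begin{equation}\label{eq:cell}
\LL\zeta^z=\LL w,\qquad \|\zeta^z\|_{H^3(g_zB)}\le\mu(\sigma(z))\,\|w\|_{H^3(g_zB^-)} .
\end{equation}

If $w$ vanishes on $g_zB$, take $\zeta^z=0$. Otherwise write $\tau=\tau(z)$. By \eqref{eq:ttau}, the entries of the matrix $g_z$ are $O(\tau^2)$, and $g_zB^-$ lies in a region $T\le t\lesssim\tau^2$. Integrate the square of \eqref{eq:holder} in time and change variables. For $h\in\R^3$ this gives
\[
\|\partial\varphi_z(\cdot+h)-\partial\varphi_z\|_{L^2(B^-\cap(B^--h))}\lesssim\tau^C|h|^{\vartheta_2},
\]
with $C$ independent of $z$. The function $\Phi_z$ is $O(\tau^{-\delta})$ in $C^4(B^-)$. It follows that $\|w_z\|_{H^{1+\vartheta_2/2}(B^-)}\lesssim\tau^C$.

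On the other hand, $\|w_z\|_{H^1(B^-)}\lesssim\tau^{-\delta}$ by Lemma \ref{lem:energy}. By interpolation there is $s\in(1,2)$, independent of $z$, such that
\[
\|w_z\|_{H^s(B^-)}\lesssim\tau^{-\delta/2}.
\]

Let $\chi_0(x)$ be a cutoff equal to $1$ for $|x|\le0.15$ and supported in $|x|<0.2$. By Fubini's theorem and Chebyshev's inequality, there is $t_1\in[0.89,0.9]$ such that
\[
\|\chi_0w_z[t_1]\|_{\mathcal H^s}\lesssim\tau^{-\delta/2},\qquad \|\chi_0w_z[t_1]\|_{\mathcal H^3}\lesssim\|w_z\|_{H^3(B^-)} .
\]
Apply Lemma \ref{lem:local}, starting at time $t_1$, to the data $\chi_0\Phi_z[t_1]$ and $\chi_0w_z[t_1]$. By finite speed of propagation, the resulting solutions agree with $\Phi_z$ and $\varphi_z$ on $B$. Then $\zeta^z=(w_z-w^{lin})\circ g_z^{-1}$ satisfies \eqref{eq:cell}, with $\mu(\sigma)=Ce^{-\delta\sigma/2}$.

\emph{Step 2: gluing.} The cylinder has bounded geometry. So we can choose points $z_i$ and a partition of unity $\chi_i$ with the following properties. Each $\chi_i$ is supported in $g_{z_i}B$, the derivatives of the $\chi_i$ are uniformly bounded, and the families $g_{z_i}B$ and $g_{z_i}B^-$ have bounded overlap. For large $\sigma$ put $\zeta=\sum\chi_i\zeta^{z_i}$. This function has compact support in each slab, and \eqref{eq:cell} gives
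\[
\LL(w-\zeta)=-\sum_i[\LL,\chi_i]\zeta^{z_i}.
\]
The commutators are of first order.

Fix a large $\sigma_0$ and let
\[
X(\sigma_1)=\int_{\sigma_0}^{\sigma_1}e^{2\delta\sigma}\|w\|_3^2\,d\sigma .
\]
This is finite for each $\sigma_1$. If $g_{z_i}B$ meets $\{\sigma_0\le\sigma\le\sigma_1\}$, then $g_{z_i}B^-\subset\{\sigma_0-1\le\sigma\le\sigma_1\}$. Squaring \eqref{eq:cell} and summing over these cells gives
\[
\int_{\sigma_0}^{\sigma_1}e^{2\delta\sigma}\Big(\|\zeta\|_3^2+\|\LL(w-\zeta)\|_2^2\Big)d\sigma\le C(\sigma_0)+C\mu(\sigma_0-1)^2X(\sigma_1).
\]
Now apply Lemma \ref{lem:damp}(ii) to $w-\zeta$. We obtain
\[
X(\sigma_1)\le C'(\sigma_0)+C'\mu(\sigma_0-1)^2X(\sigma_1),
\]
where $C'$ is independent of $\sigma_0$ and $\sigma_1$. For $\sigma_0$ large the last term can be absorbed, so $X$ is bounded. Thus the $H^3$ norm of $w$ on the slab $[\sigma,\sigma+1]\times\Hy^2$ is $O(e^{-\delta\sigma})$. The lemma follows from the embedding $H^3\subset C^1$ in three dimensions.
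\end{proof}

We can now commute with vector fields. Put $e_n=\sum_{|\alpha|\le n}\|Y^\alpha w\|_1$.

\begin{lem}\label{lem:commute}
$e_k\lesssim e^{-\delta\sigma}$.
\end{lem}

\begin{proof}
We show by induction on $n\le k$ that $e_n\lesssim e^{-\delta\sigma}$. The case $n=0$ is Lemma \ref{lem:energy}. Let $n\ge1$ and $|\alpha|\le n$. By Lemma \ref{lem:damp}(i), applied to the vector of all such $Y^\alpha w$, it suffices to show that $\|\LL Y^\alpha w\|_0=o(1)e_n$.

By \eqref{eq:diff}, $\LL Y^\alpha w$ is a finite sum of terms. Each term is a bounded coefficient times one or more factors of the form $Y^\beta w$ or $DY^\beta w$. The orders $|\beta|$ add up to at most $n$. If there is only one factor, then the coefficient contains a derivative of $\Phi$ and is $O(e^{-\delta\sigma})$.

Suppose first that at most one factor has positive order. Put a factor of highest order in $L^2$. The others are $O(e^{-\delta\sigma})$ pointwise, by Lemma \ref{lem:C1}. So the term has norm $O(e^{-\delta\sigma}e_n)$.

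Suppose next that at least two factors have positive order. Then every order is at most $n-1$. For $2\le q<\infty$, the embedding $H^1(\Hy^2)\subset L^q$ and Lemma \ref{lem:sob} give
\[
\|Y^\beta w\|_{L^q}\lesssim e_{|\beta|},\qquad \|DY^\beta w\|_{L^q}\lesssim e_{|\beta|+1}.
\]
By H\"older's inequality and the induction hypothesis, the term has norm $O(e_{n-1}e_n)$, unless two factors are of the form $DY^\beta w$ with $|\beta|=n-1$. In that case $n=2$, and all other factors have order zero and are bounded. Ladyzhenskaya's inequality then gives $\|DYw\|_{L^4}^2\lesssim e_1e_2$.

Since $e_{n-1}\to0$, every term has norm $o(1)e_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:sob} and \ref{lem:commute}, for large $\sigma$,
\begin{equation}\label{eq:weak}
|w|_{k-1}\lesssim(\cosh\rho)^{-1/2}\tau^{-\delta}\le t^{-\delta}.
\end{equation}
The rest of the support of $w$ is compact, and $\phi$ is $C^{k-1}$. Outside a compact subset of space-time we have $\phi=\iota(\varphi)$. Return to the original time coordinate. Then \eqref{eq:background} and \eqref{eq:weak} give $|\phi|_{k-1}\lesssim\jb v^{-\delta}$ everywhere.

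The equation $\Box\varphi=\Pi\A(\phi)Q(\phi,\phi)$ holds everywhere, and $\Pi\A(p)=0$. So \eqref{eq:vf} and \eqref{eq:leibniz} give
\begin{equation}\label{eq:cubic}
|\Box Z^\alpha\varphi|\lesssim\frac{|\phi|_{k-1}^3}{\jb u\jb v}\lesssim\jb v^{-1-3\delta}\jb u^{-1}\qquad(|\alpha|\le k-2).
\end{equation}
By \eqref{eq:data} and the equation, the data of $Z^\alpha\varphi$ satisfy the hypothesis of Lemma \ref{lem:fund}, up to a constant. That lemma, with $\kappa=3\delta-\gamma>0$, gives $|\varphi|_{k-2}\lesssim W_\gamma$. Composing with $\iota$ proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Under the energy hypothesis, the solution is global and smooth and lies in $\bS$, by \cite[Corollaries 1.4 and 1.6]{ST2}. So (a) holds. A nonpositively curved $\M$ admits no nonconstant harmonic map of finite energy from $\R^2$, so the hypothesis is then empty.

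For the target $\Hy^d$, project the data to a closed hyperbolic manifold and lift the resulting solution. For large $T$, the projected solution maps the connected set $[T,\infty)\times\R^2$ into an evenly covered neighborhood of the image of $p$. Its lift therefore stays in the sheet containing $p$ and obeys the same estimate, with $|\phi-p|$ read as distance.
\end{proof}

\begin{rmk}
For degree zero maps into a closed orientable surface, Lawrie and Oh \cite{LO} prove scattering up to twice the energy of the ground state. Theorem \ref{thm:main} gives the rate $W_\gamma$ in that range as well.
\end{rmk}

\section{Late-time tails and sharpness}\label{sec:tail}

For $\gamma>1$ the leading term is a multiple of the fundamental solution. Gautam \cite{G} found the same profile for linear waves on radially symmetric stationary perturbations of $\R^{1,2}$.

\begin{thm}\label{thm:tail}
Let $\phi$ be as in Theorem \ref{thm:main}, with $1<\gamma<3/2$, and suppose that $\phi$ scatters. Then there is $A\in T_p\M$ such that
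\[
\phi(t,x)=p+\frac A{\sqrt{t^2-r^2}}+O\Big(\frac{(t-r)^{1-\gamma}}{\sqrt{t^2-r^2}}\Big)\qquad\text{for }t-r\ge1 .
\]
If $X$ is a Killing field of $\M$ whose covariant derivative vanishes at $p$, then
\begin{equation}\label{eq:charge}
A\cdot X(p)=\frac1{2\pi}\int_{\R^2}X(\phi_0)\cdot\phi_1\,dx .
\end{equation}
\end{thm}

\begin{rmk}
On a symmetric space the values $X(p)$ of such fields span $T_p\M$, so \eqref{eq:charge} determines $A$ from the data. For the unit sphere centered at the origin of $\R^m$, it reads
\[
A=\frac1{2\pi}\int_{\R^2}(\phi_0\cdot p)\,\phi_1-(\phi_1\cdot p)\,\phi_0\;dx .
\]
\end{rmk}

\begin{proof}
Take $p=0$ again. The expansion follows from \eqref{eq:cubic}, \eqref{eq:lintail} and $\iota(y)=y+O(|y|^2)$.

By \eqref{eq:background}, $|\partial^i\phi|\lesssim r^{-i-\delta}$ for large $r$, locally uniformly in $t$. So $\Delta\varphi(t)$ is integrable with integral zero, and the formula for $A$ in \eqref{eq:lintail} becomes
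\[
2\pi A=\lim_{t\to\infty}\int\partial_t\varphi\,dx .
\]
The current $X(\phi)\cdot\partial^\mu\phi$ is divergence free, and by the same bound it has no flux at spatial infinity. Hence $\int X(\phi)\cdot\partial_t\phi\,dx$ is conserved.

Near $p$ we have $\Pi X(\phi)=X(p)+O(|\phi|^2)$, by the hypothesis on $X$. The components of $X(\phi)$ and $\partial_t\phi$ orthogonal to $T_p\M$ are $O(|\phi|)$ and $O(|\phi||\partial_t\phi|)$. Therefore
\[
X(\phi)\cdot\partial_t\phi=X(p)\cdot\partial_t\varphi+O(|\phi|^2|\partial_t\phi|).
\]
The error has $L^1$ norm at most a constant times $\|W_\gamma(t)\|_{L^4}^2\|\partial_t\phi\|_{L^2}\lesssim t^{-1/2}$. Letting $t\to\infty$ gives \eqref{eq:charge}.
\end{proof}

\begin{prop}[Sharpness]
For every $\gamma\in(0,3/2)$ and every $\M$ of positive dimension, there is a smooth scattering wave map satisfying \eqref{eq:data} such that $|\phi-p|\gtrsim W_\gamma$ for $t\ge\max(r,4)$.
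\end{prop}

\begin{proof}
Let $f$ be the free wave with data $\big(0,(1+|x|^2)^{-(1+\gamma)/2}\big)$. For a small nonzero $\xi\in T_p\M$, the map $\phi=\exp_p(f\xi)$ is a wave map with $|\phi-p|\approx f$. It satisfies (b) by Lemma \ref{lem:fund}.

Let $t\ge\max(r,4)$, and let $T$ be dyadic with $1\le T\le t/4$. On the set
\[
\{y:\ T/2<|y|\le T,\ x\cdot y\ge r|y|/2\}
\]
we have $0<t^2-|x-y|^2\le2v(u+T)$. Poisson's kernel is positive, so
\[
f\gtrsim\sum_{1\le T\le t/4}\frac{T^{1-\gamma}}{\sqrt{v(u+T)}} .
\]
This sum is comparable to the one in \eqref{eq:sum}, and hence to $W_\gamma$.
\end{proof}

For compactly supported data, the main theorem of \cite{W} controls one more derivative than \eqref{eq:main}. We close by showing that these bounds also hold for large data.

\begin{prop}
Let $k\ge4$. Let $\phi$ be a scattering wave map with $H^{k+1}_{loc}\times H^k_{loc}$ data given at $t=2$ and equal to $(p,0)$ outside the unit disc. Then, in the region $t\ge\max(2,r+1)$,
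\[
|\phi-p|+\sum_{|\alpha|\le k-2}\Big(|\partial_tL^\alpha\phi|+\sum_i|L^iL^\alpha\phi|\Big)\lesssim\tau^{-1}.
\]
\end{prop}

\begin{proof}
The bound on $\phi-p$ is Theorem \ref{thm:main} with $\gamma>1$. The arguments of Section \ref{sec:main} apply in the present coordinates with $\Phi=0$, $w=\varphi$ and $1/3<\delta<1/2$.

Let $|\alpha|\le k$. Each term of $\LL L^\alpha\varphi$ is bounded by a product of three derivatives of $\varphi$ of total order at most $k+2$. The two of lowest order have order at most $(k+2)/2\le k-1$, so they are $O(t^{-\delta})$ by \eqref{eq:weak}. The third has $L^2(\Hy^2)$ norm $O(e_k)$. Hence
\begin{equation}\label{eq:toporder}
\|(\cosh\rho)^{1/2}\LL L^\alpha\varphi\|_0\lesssim\tau^{-3\delta}.
\end{equation}

Section 6 of \cite{W} introduces the $\partial_t$-energy $\mathcal E_\tau$ and the conformal energy $\mathcal F_\tau$ on hyperboloids. For functions supported in $\{u\ge1\}$, the energy inequalities proved there and Cauchy--Schwarz give
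\[
(\mathcal E_\tau+\mathcal F_\tau)[\psi]\Big|_{\tau_0}^{\tau_1}\lesssim\int_{\tau_0}^{\tau_1}\|(\cosh\rho)^{1/2}\LL\psi\|_0\,d\tau .
\]
The global Sobolev inequality of \cite{W} gives
\[
\tau\Big(|\partial_t\psi|+\sum_i|L^i\psi|\Big)\lesssim\sum_{|\beta|\le2}(\mathcal E_\tau+\mathcal F_\tau)[L^\beta\psi].
\]
Since $3\delta>1$, estimate \eqref{eq:toporder} shows that both energies of $L^\alpha\varphi$ are bounded for $|\alpha|\le k$. The claim follows for $\varphi$, and then for $\phi=\iota(\varphi)$.
\end{proof}

\end{document}
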